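\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newenvironment{proofof}[1]{\begin{proof}[Proof (of #1)]}{\end{proof}}

\newcommand{\calK}{\mathcal{K}}
\newcommand{\calT}{\mathcal{T}}

\title{The $k$ Smallest Spanning Trees in Logarithmic Time per Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper considers the problem of listing the $k$ smallest spanning trees of a weighted graph with $n$ nodes and $m$ edges. We show that, once a minimum spanning tree is known, they can be listed in order of weight in deterministic time $O(m+k\log k)$. Since the 1990s, the best known dependence on $k$ has been $O(k\min\{n,k\}^{1/2})$ for general graphs and $O(k\log^3 n)$ for planar graphs. The algorithm uses two ideas that have analogues in dynamic complexity. (1)~By a bridge boundedness property, only trees within $\lceil\log k\rceil$ edge changes of the minimum spanning tree matter. (2)~All relevant change sequences of this length can be followed simultaneously, by prefetching two changes ahead. For $k\le m$, the running time is optimal among comparison-based algorithms.
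\end{abstract}

\section{Introduction}\label{section:introduction}

In the \emph{$k$ smallest spanning trees} problem, the input is a connected graph with edge weights and a number $k$. The task is to find $k$ distinct spanning trees such that no remaining spanning tree is lighter than one of them. Together with $k$ shortest paths, it is one of the basic problems of $k$-best enumeration~\cite{Eppstein16}. Every tree after the first can be described by an earlier tree and one exchange of edges. The output thus has size $O(n+k)$, and it is natural to ask whether it can be computed in time nearly linear in $m+k$.

For paths that may repeat nodes, Eppstein gave such an algorithm~\cite{Eppstein98}. For spanning trees the question has remained open. Apart from a nearly linear preprocessing, the algorithm of Gabow~\cite{Gabow77} takes time $O(km\,\alpha(m,n))$ and that of Katoh, Ibaraki and Mine~\cite{KatohIM81} takes time $O(km)$. Eppstein~\cite{Eppstein92} obtained $O(k^2)$, Frederickson~\cite{Frederickson97} obtained $O(k\min\{m,k\}^{1/2})$, and sparsification~\cite{EppsteinGIN97} lowered this to $O(k\min\{n,k\}^{1/2})$. To our knowledge, this is still the best bound. Nearly linear bounds are known for planar graphs, namely $O(n+k\log^3n)$~\cite{Frederickson97}, and for graphs of bounded treewidth~\cite{EppsteinK17}.

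The square root comes from a data structure that maintains a cheapest exchange of edges under long sequences of changes, in many versions at once. Amortized bounds such as those of~\cite{HolmLT01} need not survive this branching into versions. The recent structure with polylogarithmic worst-case update time~\cite{MeierhansPY26} is randomized, and its guarantees concern the minimum spanning tree rather than a cheapest exchange.

We follow a different route, which has parallels in the work of Schwentick, Vortmeier and Zeume on dynamic complexity under definable changes~\cite{SchwentickVZ17}. To maintain a spanning forest under large insertions, they prove a \emph{bridge boundedness property}: a path with many new edges, called bridges, can be replaced by one with fewer. The stored information about the old forest therefore has to be combined only a few times. They also show that a logarithmic number of future changes can be handled by \emph{prefetching}. One thread is started for every possible change sequence, and threads are abandoned once they become irrelevant.

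\paragraph*{Contributions}
We show that, given a minimum spanning tree, the $k$ smallest spanning trees can be listed in sorted order in time $O(m+k\log k)$ (Theorem~\ref{theorem:main}). This answers the question above, and it also improves the bound for planar graphs when $k$ is polynomial in $n$.\footnote{For general graphs, the term $k\min\{n,k\}^{1/2}$ is asymptotically smaller than $k\log k$ only if $k$ exceeds $2^{\sqrt n}$.}

In Section~\ref{section:changes} we assign to each spanning tree a change sequence that starts at the minimum spanning tree and inserts one bridge per change. In Section~\ref{section:bridges} we show that $\lceil\log k\rceil$ bridges suffice. In~\cite{SchwentickVZ17} the bridge bound results from counting logical types. Here it results from counting lighter trees. The algorithm can therefore work in $\lceil\log k\rceil$ rounds, with at most $k$ threads in each.

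The main work is to carry out a round in time $O(k)$, although a single thread can have many possible changes. We do this in Section~\ref{section:prefetch}. The useful changes of a thread are prefetched by its parent, which finds them among pairs of its own useful changes. Section~\ref{section:lower} gives a matching lower bound for $k\le m$.

\paragraph*{Related work}
Several ingredients come from earlier work. Partitioning a solution space by fixing elements is the method of Lawler~\cite{Lawler72}. It underlies the algorithms cited above and those of Kapoor and Ramesh~\cite{KapoorR95}, who list \emph{all} spanning trees in sorted order with $O(\log n)$ time per tree after a polynomial preprocessing. Eppstein~\cite{Eppstein92} observed that only $O(k)$ edges can change their status. We apply a restriction of this kind in every thread. Generating the next level from pairs of siblings is familiar from frequent itemset mining~\cite{AgrawalS94}.

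Heap selection was used for $k$-best problems in~\cite{Frederickson97,Eppstein98}, and together with range minima in~\cite{BrodalFGL09}. Cutting and pasting Euler tours is standard for dynamic trees~\cite{HenzingerK99}. The prefetching method of~\cite{SchwentickVZ17} goes back to the squirrel technique of~\cite{ZeumeS14}.

\section{Preliminaries}\label{section:preliminaries}

Throughout, $G=(V,E)$ is a connected undirected graph with $n\ge2$ nodes, $m$ edges and weights $w\colon E\to\mathbb R$. Parallel edges are allowed, and loops are not. We assume $k\ge2$ and take logarithms to base $2$. Spanning trees are identified with their edge sets, and $w(T)$ is the sum of the weights in $T$. We fix a linear order $\prec$ on $E$ that sorts edges by weight and breaks ties by index.

For a spanning tree $T$ and an edge $g\notin T$, let $P_T(g)\subseteq T$ be the path between the end nodes of $g$. A \emph{swap} of $T$ is a pair $s=(e,g)$ with $g\notin T$ and $e\in P_T(g)$. It yields the spanning tree $s(T)=T-e+g$, and its \emph{cost} is $c(s)=w(g)-w(e)$. For $T'=T-e+g$ and $g'\notin T\cup\{g\}$ we have
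\begin{equation}\label{eq:paths}
\begin{aligned}
P_{T'}(g')&=P_T(g') &&\text{if } e\notin P_T(g'),\\
P_{T'}(g')&\subseteq P_T(g')\cup P_T(g)\cup\{g\} &&\text{otherwise.}
\end{aligned}
\end{equation}
For the second line, replace $e$ on $P_T(g')$ by the rest of the cycle $P_T(g)+g$. The result is a walk in $T'$ between the end nodes of $g'$.

We fix a minimum spanning tree $M$. All swaps of $M$ have non-negative cost. Borrowing the term from~\cite{SchwentickVZ17}, we call the edges in $T\setminus M$ the \emph{bridges} of $T$. Their number is the \emph{level} of~$T$.

A \emph{solution} for $(G,w,k)$ is a sequence $T_1,\dots,T_k$ of distinct spanning trees such that $w(T_1)\le\dots\le w(T_k)\le w(U)$ for all other spanning trees $U$. If there are fewer than $k$ spanning trees, all of them are listed in order of weight. As in earlier work, only $T_1$ is written out. Every other $T_i$ is given by an index $h<i$ and a swap $s$ with $T_i=s(T_h)$.

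Algorithms run on a random access machine with words of $\Theta(\log(m+k))$ bits. Weights are accessed only by additions, subtractions and comparisons, at unit cost. We use the following known results, all of which are deterministic.
\begin{description}
\item[(T1)] The $r$ smallest of $N$ keys can be selected in time $O(N)$~\cite{BlumFPRT73}. By radix sort, $O(N)$ tuples of constant length, whose entries are non-negative integers of size $O(N)$, can be sorted in time $O(N)$.
\item[(T2)] An array of $N$ keys can be preprocessed in time $O(N)$ so that the position of a minimum of any subarray can be found in constant time~\cite{BenderF00}.
\item[(T3)] A \emph{heap} is a binary tree with keys in which no child has a smaller key than its parent. If children and keys can be computed in constant time, then $r$ entries with smallest keys (all entries, if there are fewer) can be found in time $O(r)$~\cite{Frederickson93}.\footnote{Equal keys can be ordered by the time at which the entries are first accessed.} For a union of $q$ heaps the time is $O(q+r)$, since the roots can be joined by $q-1$ dummy entries with key $-\infty$.
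\item[(T4)] Heaviest edges of the paths $P_M(g)$, for all $g\notin M$, can be found in total time $O(m)$~\cite{King97,Hagerup09}.
\end{description}

\section{Spanning Trees and Change Sequences}\label{section:changes}

A spanning tree can usually be reached from $M$ by many sequences of swaps. In this section we single out one of them, along which the weight never decreases and every swap adds a bridge.

A \emph{state} is a pair $(T,F)$ of a spanning tree and a set $F\subseteq E$ of \emph{free} edges. The states are generated from the initial state $(M,E)$ as follows. A swap $(e,g)$ of $T$ is \emph{free} in $(T,F)$ if $e,g\in F$. Each free swap produces a \emph{child} $(T-e+g,F')$, where
\[
F'=F\setminus\big(\{g'\in E\setminus T\mid g'\preceq g\}\cup\{e'\in P_T(g)\mid e'\succeq e\}\big).
\]
By $\calT(T,F)$ we denote the set of spanning trees that agree with $T$ on all edges outside $F$.

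\begin{lemma}\label{lemma:states}
The following holds for every state $(T,F)$.
\begin{enumerate}
\item[(a)] The sets $\calT(T',F')$ of its children partition $\calT(T,F)\setminus\{T\}$. A tree $U$ from this set belongs to the child for the swap $(e,g)$, where $g$ is the least edge of $U\setminus T$ and $e$ is the greatest edge of $P_T(g)\setminus U$.
\item[(b)] Every free swap has non-negative cost.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $(T',F')$ be the child for a free swap $(e,g)$. The complement of $F'$ is the union of three sets. On $E\setminus F$, the tree $T'$ agrees with $T$. Of the edges $g'\notin T$ with $g'\preceq g$, it contains only $g$. Of the edges $e'\in P_T(g)$ with $e'\succeq e$, it contains all but $e$. Hence $U\in\calT(T',F')$ if and only if $U\in\calT(T,F)$, $g$ is the least edge of $U\setminus T$, and $e$ is the greatest edge of $P_T(g)\setminus U$.

Every $U\in\calT(T,F)\setminus\{T\}$ determines exactly one such pair. Indeed, $U\setminus T$ is non-empty because $|U|=|T|$, and $P_T(g)\setminus U$ is non-empty because $U$ has no cycle. The pair is a free swap, since $U$ and $T$ differ on both of its edges.

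(b) The statement holds for $(M,E)$. Assume that it holds for $(T,F)$, and let $(e',g')$ be a free swap of the child $(T',F')$ for $(e,g)$. As $e,g\notin F'$, we have $e'\in T$ and $g'\notin T\cup\{g\}$. If $e'\in P_T(g')$, then $(e',g')$ is a free swap of $(T,F)$ and we are done. Otherwise \eqref{eq:paths} gives $e\in P_T(g')$ and $e'\in P_T(g)$. The first fact makes $(e,g')$ a free swap of $(T,F)$, so $w(e)\le w(g')$. The second, together with $e'\in F'$, gives $e'\prec e$. Thus $w(e')\le w(e)\le w(g')$.
\end{proof}

In part (a), the child $T'$ that receives $U$ satisfies $|U\setminus T'|=|U\setminus T|-1$. By induction, every $U\in\calT(T,F)$ occurs in exactly one descendant of $(T,F)$, which lies $|U\setminus T|$ generations below it, and no other trees occur among the descendants. In particular, every spanning tree occurs in exactly one state, and the depth of this state is its level.

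From now on we identify a spanning tree with its state and speak of its parent, its children and its free swaps. By part (b), no tree is lighter than its parent.

\begin{example}\label{example:small}
Let $G$ have the edges $e_1=\{1,2\}$, $e_2=\{2,3\}$, $g_1=\{1,3\}$ and $g_2=\{2,3\}$, with weights $1,2,3$ and $5$. Then $M=\{e_1,e_2\}$ has three children, for the swaps $(e_2,g_1)$, $(e_1,g_1)$ and $(e_2,g_2)$. Their sets of free edges are $\{e_1,g_2\}$, $\{g_2\}$ and $\{e_1\}$. Only the first child has a free swap, namely $(e_1,g_2)$. It leads to the fifth and last spanning tree, $\{g_1,g_2\}$.
\end{example}

\section{Bridge Boundedness and Threads}\label{section:bridges}

We now state the main result and describe the algorithm. Its implementation is the subject of the next section.

\begin{theorem}\label{theorem:main}
Given a weighted graph with $m$ edges, a minimum spanning tree and a number $k$, the $k$ smallest spanning trees can be listed in order of weight in deterministic time $O(m+k\log k)$.
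\end{theorem}

With the minimum spanning tree algorithms of~\cite{Chazelle00,KargerKT95,CheritonT76}, this gives the following bounds.

\begin{corollary}
The $k$ smallest spanning trees can be listed in order of weight in deterministic time $O(m\,\alpha(m,n)+k\log k)$ and in expected time $O(m+k\log k)$. For simple planar graphs, deterministic time $O(n+k\log k)$ suffices.
\end{corollary}

The algorithm only follows short change sequences. This is justified by the following bridge boundedness property: any bridge can be replaced by an old edge without increasing the weight, so a tree with many bridges is preceded by many other trees.

\begin{lemma}\label{lemma:bridges}
If a spanning tree $U$ has $d$ bridges, then there are at least $2^d$ spanning trees of level at most $d$ and weight at most $w(U)$.
\end{lemma}
\begin{proof}
Let $g$ be a bridge of $U$. Its end nodes lie in different components of $U-g$, so some edge $e\in P_M(g)$ joins these two components. Since $(e,g)$ is a swap of $M$, we have $w(e)\le w(g)$. Thus $U-g+e$ is a spanning tree of weight at most $w(U)$ whose bridges are those of $U$ except $g$. Repeating this step yields, for each subset $B$ of the bridges of $U$, a tree of weight at most $w(U)$ with bridge set exactly $B$.
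\end{proof}

Let $D=\lceil\log k\rceil$. The algorithm works in rounds $j=1,\dots,D$. Round $j$ determines a set $\calK_j$ of at most $k$ trees of level $j$ and a \emph{cut-off} $\theta_j$. Each tree in $\calK_j$ stands for a thread that has performed $j$ changes and has not been abandoned.

Initially, $\calK_0=\{M\}$ and $\theta_0=\infty$. The \emph{candidates} of round $j$ are all spanning trees of level $j$ with weight less than $\theta_{j-1}$.
\begin{itemize}
\item If there are fewer than $k$ candidates, then $\calK_j$ consists of all of them and $\theta_j=\theta_{j-1}$.
\item Otherwise $\calK_j$ consists of $k$ lightest candidates, with ties broken arbitrarily, and $\theta_j$ is the largest weight in $\calK_j$.
\end{itemize}
This definition has three immediate consequences.
\begin{description}
\item[(K1)] The cut-offs do not increase, and $\calK_j$ contains all trees of level $j$ with weight less than~$\theta_j$.
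\item[(K2)] For $j\ge1$, the parent of a tree in $\calK_j$ has weight less than $\theta_{j-1}$ and thus is in $\calK_{j-1}$.
\item[(K3)] If $\theta_j<\infty$, then some $\calK_i$ with $i\le j$ contains $k$ trees of weight at most $\theta_j$.
\end{description}
A tree in $\calK_j$ with $j\ge1$ is stored as a \emph{record} of constant size. The record holds its weight, its level, a pointer to the record of its parent, and the swap that leads from the parent to the tree.

\begin{proposition}\label{proposition:rounds}
Round $1$ can be carried out in time $O(m+k\log k)$, and every further round in time $O(k)$.
\end{proposition}

We prove the proposition in Section~\ref{section:prefetch} and first derive the theorem from it.

\begin{proofof}{Theorem~\ref{theorem:main}}
By Proposition~\ref{proposition:rounds}, the set $\calK=\calK_0\cup\dots\cup\calK_D$ can be computed in time $O(m+k\log k)$. We claim that for every spanning tree $U\notin\calK$, there are $k$ trees in $\calK$ of weight at most $w(U)$.

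If $w(U)\ge\theta_D$, this follows from (K3). So let $w(U)<\theta_D$. By (K1), the level of $U$ exceeds $D$. Its ancestor of level $D$ has weight at most $w(U)$. Applied to this ancestor, Lemma~\ref{lemma:bridges} provides $2^D\ge k$ trees of level at most $D$ and weight at most $w(U)$. By (K1), all of them are in $\calK$. This proves the claim. It also shows that $\calK$ contains all spanning trees if $|\calK|<k$.

Order $\calK$ by weight and, among equal weights, by level. By the claim, the first $\min\{k,|\calK|\}$ trees form a solution. The first is $M$, and every other tree comes after its parent, which is in $\calK$ by (K2). So the records provide the required representation. Selecting these trees from the at most $kD+1$ records and sorting them takes time $O(k\log k)$.
\end{proofof}

\section{Prefetching Pairs of Swaps}\label{section:prefetch}

In this section we prove Proposition~\ref{proposition:rounds}. We first outline the idea.

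A thread has no time to search the graph for its cheap swaps. It cannot even scan the cheap swaps of its parent, since the parent may have $k$ children. Instead, the parent looks two changes ahead, for all its children at once. It needs only the edges of its own surviving swaps for this, so the threads of one round together handle only $O(k)$ edges.

Three lemmas make this work. The first describes the grandchildren of a tree by pairs of its swaps. The second provides a small description of a tree that can be passed on to its children. The third shows that, in this description, the swaps that can be paired with a given swap form six ranges.

Let $s=(e,g)$ and $s'=(e',g')$ be swaps of $T$. We call $s'$ a \emph{partner} of $s$ if $e'\notin P_T(g)$. In this case $e\ne e'$ and $g\ne g'$, and we write $T[s,s']=T-e-e'+g+g'$. This set has weight $w(T)+c(s)+c(s')$.

\begin{lemma}\label{lemma:pairs}
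The grandchildren of $T$ are exactly the sets $T[s,s']$, where $s$ and $s'$ are free swaps of $T$ and $s'$ is a partner of $s$. Each grandchild arises from at most two pairs $(s,s')$.
\end{lemma}
\begin{proof}
By Section~\ref{section:changes}, the grandchildren of $T$ are the spanning trees that result from $T$ by removing two free edges and adding two other free edges.

Let $e_1,e_2$ be distinct edges of $T$. Then $T-e_1-e_2$ has three components $Z_0,Z_1,Z_2$, where $e_i$ joins $Z_0$ and $Z_i$. An edge $g\notin T$ between different components has one of three \emph{types}, given by the pair of components that it joins. The set $P_T(g)\cap\{e_1,e_2\}$ is $\{e_1\}$ for type $Z_0Z_1$, it is $\{e_2\}$ for type $Z_0Z_2$, and it is $\{e_1,e_2\}$ for type $Z_1Z_2$. For an edge inside one component it is empty. Two edges complete $T-e_1-e_2$ to a spanning tree if and only if both have a type and the types differ.

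If $(e',g')$ is a partner of $(e,g)$, then $P_T(g)$ meets $\{e,e'\}$ in $\{e\}$, while $P_T(g')$ contains $e'$. So $g$ and $g'$ have different types, and $T[s,s']$ is a spanning tree. It is a grandchild if both swaps are free.

Conversely, consider a grandchild. Its two new edges have different types, so one of them, say $g$, does not have type $Z_1Z_2$. Then $P_T(g)$ contains exactly one of the two removed edges. Call this edge $e$ and the other one $e'$. The second new edge $g'$ has a type different from that of $g$, and hence $e'\in P_T(g')$. Thus $(e,g)$ and $(e',g')$ are free swaps, and the second is a partner of the first. Finally, for a given grandchild, the choice of $g$ among its two new edges determines the pair.
\end{proof}

The parent of $T[s,s']$ need not be $s(T)$ or $s'(T)$. In Example~\ref{example:small}, the tree $\{g_1,g_2\}$ arises from $s=(e_2,g_2)$ and $s'=(e_1,g_1)$, while its parent is reached by the third swap of $M$.

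We describe trees by words. Take a closed walk in $T$ that traverses every edge of $T$ exactly twice. Write down each edge of $T$ whenever it is traversed. Write down each edge outside $T$ twice as well, once during some visit of each of its end nodes. We call the resulting cyclic word a \emph{tour} of $T$. For $X\subseteq E$, an \emph{$X$-tour} of $T$ is obtained from a tour by erasing all letters outside $X$. Two letters \emph{cross} if their occurrences alternate.

\begin{lemma}\label{lemma:tours}
Let $W$ be an $X$-tour of $T$.
\begin{enumerate}
\item[(a)] No two edges of $T\cap X$ cross in $W$. Edges $e\in T\cap X$ and $g\in X\setminus T$ cross if and only if $e\in P_T(g)$.
\item[(b)] If $(e,g)$ is a swap of $T$ and $W=e\,W_1\,g\,W_2\,e\,W_3\,g\,W_4$, then $g\,W_2\,e\,W_1\,g\,W_4\,e\,W_3$ is an $X$-tour of $T-e+g$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both statements are preserved when other letters are erased, so let $X=E$.

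(a) The two occurrences of $e\in T$ split $W$ into two parts, one written in each component of $T-e$. A letter therefore crosses $e$ if and only if it is another edge between these components. These edges are exactly the $g\notin T$ with $e\in P_T(g)$.

(b) Let $e=\{x,y\}$ and $g=\{u,v\}$, named such that the walk traverses $e$ from $y$ to $x$, follows $W_1$ to $u$ and $W_2$ back to $x$, traverses $e$ to $y$, and follows $W_3$ to $v$ and $W_4$ back to $y$. The new walk traverses $g$ from $v$ to $u$, follows $W_2$ to $x$, where it writes $e$, and follows $W_1$ to $u$. It then traverses $g$ to $v$, follows $W_4$ to $y$, where it writes $e$ again, and follows $W_3$ to $v$. This yields the stated word as a tour of $T-e+g$.
\end{proof}

We store an $X$-tour by cutting it open anywhere and numbering its positions $1,\dots,N$. For $e\in T\cap X$, let $\ell(e)<r(e)$ be its two positions. By Lemma~\ref{lemma:tours}(a), any two intervals $[\ell(e),r(e)]$ are nested or disjoint. A \emph{range condition} on $e$ has the form $\ell(e)\in I$ or $r(e)\in I$, for an interval $I$.

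\begin{lemma}\label{lemma:ranges}
An $X$-tour of $T$ of length $N$ can be preprocessed in time $O(N)$ such that the following is possible in constant time. Given the positions of an edge $g\in X\setminus T$, compute six mutually exclusive range conditions such that an edge $e\in T\cap X$ satisfies one of them if and only if $e\notin P_T(g)$.
\end{lemma}
\begin{proof}
Add a dummy tree edge with positions $0$ and $N+1$. A tree edge $e$ \emph{covers} a position $p$ if $\ell(e)\le p<r(e)$. The \emph{depth} of $p$ is the number of tree edges that cover it. One scan with a stack computes, for every position, its depth and the innermost edge that covers it. We prepare the array of depths according to (T2).

Let $a<b$ be the positions of $g$. Choose a position $p\in[a,b-1]$ of minimum depth, and let $z$ be the innermost edge that covers $p$. We claim that $\ell(z)<a$ and $b<r(z)$. If $\ell(z)>a$, let $q=\ell(z)-1$. If instead $r(z)<b$, let $q=r(z)$. In both cases $q\in[a,b-1]$ and $z$ does not cover $q$. Every edge that covers $q$ encloses $z$, and so also covers $p$. Hence $q$ has smaller depth than $p$, a contradiction.

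The six conditions are
\begin{align*}
&(1)\quad \ell(e)\le\ell(z), &&(3)\quad \ell(z)<r(e)<a, &&(5)\quad p<r(e)<b,\\
&(2)\quad \ell(e)>r(z), &&(4)\quad a<\ell(e)\le p, &&(6)\quad b<\ell(e)<r(z).
\end{align*}
By Lemma~\ref{lemma:tours}(a), we have to show that they describe the tree edges that do not cross $g$.

Suppose first that $e$ is not strictly inside $z$. Then its interval contains that of $z$ or is disjoint from it, so $e$ does not cross $g$. It satisfies exactly one of (1) and (2). It satisfies none of (3)--(6), which require an occurrence strictly between $\ell(z)$ and $r(z)$.

Now suppose that $e$ is strictly inside $z$. Then (1) and (2) fail. By the choice of $z$, the edge $e$ does not cover $p$, which leaves two cases.
\begin{itemize}
\item If $r(e)\le p$, then (5) and (6) fail and $e$ does not enclose $b$. So $e$ does not cross $g$ if and only if $r(e)<a$ or $\ell(e)>a$. These are the exclusive cases (3) and (4).
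\item If $\ell(e)>p$, then (3) and (4) fail and $e$ does not enclose $a$. So $e$ does not cross $g$ if and only if $r(e)<b$ or $\ell(e)>b$. These are the exclusive cases (5) and (6).\qedhere
\end{itemize}
\end{proof}

\begin{proofof}{Proposition~\ref{proposition:rounds}}
For $j\ge1$ and $T\in\calK_{j-1}$, let $S(T)$ be the set of swaps that lead from $T$ to its children in $\calK_j$. Let $X(T)$ be the set of edges that occur in these swaps. Besides the records, we maintain the following auxiliary data.
\begin{description}
\item[$(\star)$] After round $j$, an $X(T)$-tour of $T$ is stored for each $T\in\calK_{j-1}$. With each swap in $S(T)$, the four positions of its two edges in this tour are stored.
\end{description}
The sets $S(T)$ with $T\in\calK_{j-1}$ have total size $|\calK_j|\le k$. The tour of $T$ has length at most $4|S(T)|$. For sorting purposes, we name a tree by its index in its set $\calK_i$, and an edge of $X(T)$ by its first position in the tour of $T$. All names are integers of size $O(k)$.

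\medskip\noindent\emph{The first round.}
The candidates correspond to all swaps of $M$. We root $M$, decompose it into heavy paths~\cite{SleatorT83}, and apply (T2) to the negated weights along each of them. This takes time $O(n)$. Every path in $M$ meets $O(\log n)$ heavy paths, so one of its heaviest edges can then be found, and the path split at this edge, in time $O(\log n)$.

We use a binary priority queue of pairs $(g,Q)$, where $Q$ is a non-empty subpath of $P_M(g)$, given by its end nodes. The key of the pair is $w(g)-w(e)$, for a heaviest edge $e$ of $Q$. Initially the queue holds all pairs $(g,P_M(g))$. By (T4), it can be built in time $O(m)$. Then we repeat the following $k$ times, or until the queue is empty: remove a pair $(g,Q)$ with minimum key, report $(e,g)$, and insert $g$ with each of the at most two non-empty parts of $Q-e$. At all times, the pairs in the queue partition the unreported swaps. Hence we obtain $\calK_1$ and $\theta_1$. The time for these steps is
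\[
O(k\log(m+k))=O\big(k\log k+k\log(1+m/k)\big)=O(k\log k+m).
\]
A depth-first traversal of $M$ establishes $(\star)$ in time $O(m+k)$.

\medskip\noindent\emph{Round $j+1$, for $j\ge1$.}
A \emph{triple} is a tuple $(T,s,s')$ with $T\in\calK_{j-1}$ and $s,s'\in S(T)$, where $s'$ is a partner of $s$. It \emph{represents} the tree $T[s,s']$, and its weight is $w(T)+c(s)+c(s')$. We claim that the triples of weight less than $\theta_j$ represent exactly the candidates of round $j+1$, each of them once or twice.

By Lemma~\ref{lemma:pairs}, every triple represents a grandchild of $T$, which has level $j+1$. As grandparents are unique, no tree is represented more than twice. Now let $U$ be a candidate and $T$ its grandparent. Write $U=T[s,s']$ as in Lemma~\ref{lemma:pairs}. Both swaps have non-negative cost by Lemma~\ref{lemma:states}(b). So $T$ and its children $s(T)$ and $s'(T)$ all have weight at most $w(U)<\theta_j$. By (K1), we get $T\in\calK_{j-1}$ and $s,s'\in S(T)$. This proves the claim.

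There can be $\Theta(k^2)$ triples, so we do not list them all. The round has four steps.

\smallskip\noindent\emph{Step 1: Ranges of partners.}
For each $T\in\calK_{j-1}$, we store the swaps $(e,g)\in S(T)$ in two arrays, one sorted by $\ell(e)$ and one by $r(e)$. Prefix counts translate an interval of tour positions into a subarray in constant time. We apply (T2) to the costs in both arrays, and Lemma~\ref{lemma:ranges} to the tour. Then we compute, for each $s\in S(T)$, at most six non-empty subarrays that together contain each partner of $s$ in $S(T)$ exactly once, and nothing else. This takes time $O(1+|S(T)|)$ for $T$, and $O(k)$ in total.

\smallskip\noindent\emph{Step 2: Selecting triples.}
Each of these subarrays $A$, for $T$ and $s$, defines a heap. Its root is the triple $(T,s,s')$, where $s'$ is a cheapest swap in $A$. Its subtrees are defined in the same way by the non-empty parts of $A$ to the left and to the right of $s'$. The keys are the weights of the triples. By (T2), children and keys can be computed on demand in constant time.

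There are at most $6k$ heaps, and every triple occurs in them exactly once. With (T3) we select $2k$ lightest triples, or all triples if there are fewer, in time $O(k)$. We discard those of weight at least $\theta_j$.

\smallskip\noindent\emph{Step 3: Records.}
Consider a remaining triple with swaps $(e,g)$ and $(e',g')$, and let $U$ be the tree it represents. By Lemma~\ref{lemma:states}(a), the parent of $U$ is $T-e^*+g^*$, where $g^*$ is the lesser of $g$ and $g'$, and $e^*$ is the greatest edge of $\{e,e'\}\cap P_T(g^*)$. By Lemma~\ref{lemma:tours}(a), these edges can be found in constant time. The other two edges form the swap from the parent to $U$. We describe $U$ by $T$ and these two consecutive swaps, and we remove duplicate descriptions by radix sort.

If fewer than $2k$ triples remained after Step~2, then they include all triples of weight less than $\theta_j$, so we have found all candidates. Otherwise we have found at least $k$ distinct candidates, and every missing candidate is at least as heavy as each of them. In both cases, (T1) yields $\calK_{j+1}$ and $\theta_{j+1}$. By (K2), the parents of the new trees are in $\calK_j$. We find their records by sorting the tuples $(T,e^*,g^*)$ together with the corresponding tuples of the trees in $\calK_j$. The step takes time $O(k)$.

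\smallskip\noindent\emph{Step 4: New tours.}
Let $T'\in\calK_j$ result from its parent $T$ by the swap $(e^*,g^*)$. Both edges are in $X(T)$. Moreover $X(T')\subseteq X(T)$, because every swap in $S(T')$ consists of edges of a triple for $T$. For the same reason, the positions of these edges in the tour of $T$ are known.

Lemma~\ref{lemma:tours}(b) turns the stored tour of $T$ into an $X(T)$-tour of $T'$ by rearranging four blocks. We do not write out this word. The new position of any one letter can be computed in constant time from its old position, the length of the tour and the four positions of $e^*$ and $g^*$. For each swap in $S(T')$, we compute the four new positions $p$ of its edges and form the pairs $(T',p)$.

Over all $T'\in\calK_j$, this gives at most $4k$ pairs. We sort them by a single radix sort and remove duplicates. The letters that belong to $T'$ then form an $X(T')$-tour of $T'$, and their ranks are the positions required in $(\star)$. This step also takes time $O(k)$, which completes the round.
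\end{proofof}

\section{A Lower Bound}\label{section:lower}

Every solution starts with a minimum spanning tree, so the time for computing one cannot be saved. The usual counting argument for sorting shows that, for $k\le m$, the remaining time in Theorem~\ref{theorem:main} cannot be improved either.

\begin{proposition}
For $3\le k\le m$ there is a simple graph with $m$ edges on which every deterministic algorithm in the model of Section~\ref{section:preliminaries} needs worst-case time $\Omega(m+k\log k)$ to compute a solution, even if a minimum spanning tree is given.
\end{proposition}
\begin{proof}
Take a cycle of length $k$ and attach $m-k$ pendant edges. Each of the $k$ spanning trees omits one edge of the cycle. Give one fixed edge of the cycle the largest weight, which determines $M$. Give the other $k-1$ edges of the cycle distinct smaller weights. Their $(k-1)!$ possible orders lead to pairwise different solutions. The edges and indices that an algorithm outputs depend on the weights only through the outcomes of its comparisons. So some run makes at least $\log_3((k-1)!)=\Omega(k\log k)$ comparisons. Writing out $T_1$ takes $\Omega(m)$ steps.
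\end{proof}

\section{Conclusion}\label{section:conclusion}

We have shown that listing the $k$ smallest spanning trees costs no more, up to a constant factor, than computing one minimum spanning tree and sorting $k$ numbers by comparisons. No dynamic data structure for long change sequences is needed. Bridge boundedness limits the number of changes to $\lceil\log k\rceil$, and prefetching advances all $k$ threads by one change in time $O(k)$.

Several questions remain. Our lower bound relies on sorted output and on $k\le m$. Can the $k$ smallest spanning trees be found in arbitrary order in time $O(m+k)$, given a minimum spanning tree? Our algorithm needs to know $k$ in advance. Can the trees be produced one at a time with logarithmic worst-case delay? Finally, does the approach extend to the bases of other classes of matroids, or to spanning arborescences of directed graphs?

\end{document}
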